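\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Positivity of branching multiplicities for finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20C33; Secondary 14L30, 16G20}

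\begin{abstract}
We extend Kac's positivity conjecture from quivers to arbitrary representations of reductive groups, and Letellier's positivity theorem for tensor products of unipotent characters of $\mathrm{GL}_n(\Fq)$ to arbitrary branching problems. Over suitable finite fields of large characteristic, the multiplicities between principal series unipotent almost characters are polynomials in $q$ with nonnegative integer coefficients. The proof expresses Reeder's multiplicity formula, in every degree, through the cohomology of symplectic reductions.
\end{abstract}

\maketitle

\section{Introduction}

Let $H\subset G$ be connected reductive groups over a finite field $\Fq$, with Frobenius endomorphism $F$. The branching problem asks for the multiplicities in the restriction of a character of $G^F$ to $H^F$. For Deligne-Lusztig characters, M. Reeder \cite{R} partitioned a maximal torus of $H$ according to centralizers and replaced $F$ by its powers $F^\nu$. He showed that along an arithmetic progression the multiplicity is a polynomial in $q^\nu$, and he found its leading coefficient. D. Liu and Z. Wang \cite{LW} carried this method over to $(\mathrm{U}_{n+1},\mathrm{U}_n)$, where the polynomial is constant. They then averaged against characters of the Weyl groups, and so reduced the descent of unipotent representations to a branching problem for symmetric groups. The method has since been applied to other models with bounded multiplicities \cite{LMS, Sh, SW}. For most pairs $(G,H)$, however, the polynomial has positive degree, and its lower coefficients are hidden in an alternating sum of rational functions.

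For general linear groups such coefficients are nonnegative in two well-known cases. V. Kac \cite{Kac} conjectured this for the polynomial counting absolutely indecomposable representations of a quiver. His conjecture was proved by W. Crawley-Boevey and M. Van den Bergh \cite{CV} for indivisible dimension vectors, and by T. Hausel, E. Letellier and F. Rodriguez-Villegas \cite{HLR} in general. Letellier \cite{Le2} proved it for tensor products of unipotent characters of $\mathrm{GL}_n(\Fq)$, confirming an observation of Hiss, L\"ubeck and Mattig (see \cite{HL}). These proofs depend on the Krull-Schmidt theorem or on symmetric functions.

Less is known for other groups. S. Giannini, M. Kamgarpour, G. Nam and B. Whitbread \cite{GKNW} proposed the counting polynomials of additive character varieties as reductive analogues of certain Kac polynomials, and conjectured that their coefficients are nonnegative. Nam \cite{N} related these varieties to tensor products of Deligne-Lusztig characters in general position, and K. Jakob and Z. Yun \cite{JY} counted absolutely indecomposable $G$-bundles. In this paper we prove positivity for all reductive groups, all homomorphisms between them, and all linear representations.

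Let $R$ be the ring of integers of a number field with one nonzero integer inverted. To {\sl enlarge} $R$ means to replace it by a bigger ring of this kind. A {\sl finite field over $R$} is a finite field with a homomorphism from $R$. Let $G$ and $H$ be split connected reductive groups over $R$, let $\rho:H\to G$ be a homomorphism, and let $V$ be a representation of $H$, free of finite rank. We fix split maximal tori $T_0\subset G$ and $S_0\subset H$ with $\rho(S_0)\subset T_0$, and denote the Weyl groups by $W_G$ and $W_H$. For $\chi\in\mathrm{Irr}(W_G)$ put
\[
R^G_\chi=\frac{1}{|W_G|}\sum_{w\in W_G}\chi(w)R^G_{T_w,1},
\]
where $T_w$ is an $F$-stable maximal torus of type $w$. If $G$ is a product of general linear groups, these are exactly the irreducible unipotent characters. Class functions on $G^F$ are pulled back to $H^F$ by $\rho$. Let $\omega_V$ be the permutation character of $H^F$ on $V^F$.

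\begin{theorem}\label{main}
There is a finite-dimensional graded representation $\CH=\bigoplus_{j\geq0}\CH^j$ of $W_G\times W_H$ with the following property. After enlarging $R$, for every finite field $\Fq$ over $R$ and all $\chi\in\mathrm{Irr}(W_G)$, $\chi'\in\mathrm{Irr}(W_H)$,
\[
\langle R^G_\chi\cdot\omega_V,\,R^H_{\chi'}\rangle_{H^F}=\sum_{j\geq0}\langle\CH^j,\chi\boxtimes\chi'\rangle_{W_G\times W_H}\,q^j .
\]
In particular, this multiplicity is a polynomial in $q$ with nonnegative integer coefficients.
\end{theorem}

Call a geometric point of $V$ {\sl indecomposable} if every torus in its stabilizer is central in $H$ and acts trivially on $V$. Let $K_{H,V}(q)$ be the number of $F$-stable $H(\overline{\mathbb{F}}_q)$-orbits of indecomposable points. For the representations of a quiver, with a dimension vector of connected support, this is Kac's polynomial.

\begin{theorem}\label{kac}
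After enlarging $R$, the numbers $K_{H,V}(q)$, for $\Fq$ over $R$, are the values of a polynomial with nonnegative integer coefficients.
\end{theorem}

\begin{corollary}\label{cor}
After enlarging $R$, each of the following is given, for $\Fq$ over $R$, by a polynomial with nonnegative integer coefficients.

(i) The multiplicity $\langle R^H_{\chi_1}\cdots R^H_{\chi_n},1\rangle_{H^F}$. Its constant term is at least $\langle\chi_1\cdots\chi_n,1\rangle_{W_H}$.

(ii) The number of $H^F$-orbits on $(V\times G/P)^F$, for a parabolic subgroup $P$ of $G$.

(iii) The number of points of a generic additive character variety of $H$ with split regular semisimple orbits. Thus the positivity conjecture of \cite{GKNW} holds.
\end{corollary}

The proof follows the plan of \cite{LW}. We split the multiplicity according to centralizers, pass to large powers of $F$, and interpret the result as a character of the Weyl groups. The difference is that we keep every term. In Proposition \ref{layers} we regroup Reeder's formula as a sum of {\sl primitive terms}, indexed by the layers of an arrangement of subtori. This step takes the place of the Krull-Schmidt theorem. For large $\nu$, each primitive term counts the points of a symplectic reduction. The dimension of that reduction is twice the integer $\delta_\iota$ which bounds the degrees in \cite[Section 4]{LW}. Its cohomology is pure, so Reeder's polynomiality forces it to be even and of Tate type. Adding a generic coadjoint orbit and degenerating it to prove purity is the method of \cite{CV, HLR} for quiver varieties.

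We add three comments on the scope of these results.

\begin{itemize}
\item Outside type $A$, the $R^G_\chi$ are almost characters, and we make no positivity claim for irreducible unipotent characters. Small characteristics are excluded. For the fields of large characteristic which are lost by enlarging $R$, we obtain the trace formula (\ref{trace}), but not positivity.

\item For odd $p$, the groups of order $p^n$ with central elementary abelian Frattini subgroup correspond to the orbits of $\mathrm{GL}(E)$ on subspaces of codimension $n-\dim E$ in $E\oplus\wedge^2E$, where $E=\mathbb{F}_p^r$ and $r\leq n$. G. Higman \cite{Hi} proved that their number is polynomial on the residue classes modulo some $N$. Corollary \ref{cor} (ii), applied to completely split primes, shows that the polynomial for $p\equiv1 \bmod N$ has nonnegative integer coefficients.

\item Related purity theorems for cotangent stacks arise from cohomological integrality \cite{He, BDIKP}. We do not use them, and we do not know of a derivation of the above statements from them in the literature.
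\end{itemize}

Section \ref{sec2} introduces layers and the index sets for our sums. Section \ref{sec3} collects the facts on Deligne-Lusztig characters that we need. Section \ref{sec4} rewrites Reeder's formula in primitive terms, and Section \ref{sec5} computes these terms cohomologically. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{sec6}, and Theorem \ref{kac} in Section \ref{sec7}.

\section{Remarks on layers}\label{sec2}

\subsection{Layers and flats}
We work over $\mathbb{C}$, or over $k=\overline{\mathbb{F}}_q$ of large characteristic $p$. Write $D=(G,H,V)$, with $\rho$ understood, and use Gothic letters for Lie algebras. Let $S$ be a maximal torus of $H$, and let $\Sigma$ be the set of nonzero weights of $S$ on $\fg\oplus\fh\oplus V$. For a subset $Z$ of $S$ or of $\fs$, put
\[
D_Z=(G_Z,H_Z,V_Z).
\]
Here $G_Z$ and $H_Z$ are the connected centralizers of $Z$, and $V_Z$ is the subspace on which $Z$ acts trivially.

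A {\sl layer} is a connected component of $\bigcap_{\alpha\in\Sigma'}\ker\alpha$ for some $\Sigma'\subset\Sigma$. A {\sl flat} is a subspace $\ff=\bigcap_{\alpha\in\Sigma'}\ker d\alpha$ of $\fs$. It is the Lie algebra of a unique layer $A_\ff$ through $1$. Let $\fz$ be the smallest flat and $A=A_\fz$. The torus $A$ is central in $H$, maps to the center of $G$, and acts trivially on $V$. Put $\bar H=H/A$ and
\[
d(D)=\dim\CB_G+\dim\CB_H+\dim V-\dim\bar H,
\]
where $\CB_G$ is the variety of Borel subgroups of $G$.

\begin{lemma}\label{local}
Let $s\in S$. Then $\ff\mapsto sA_\ff$ is a bijection from the flats of $D_s$ to the layers of $D$ containing $s$, and $D_{sA_\ff}=(D_s)_\ff$.
\end{lemma}

\begin{proof}
The nonzero weights for $D_s$ are the $\alpha\in\Sigma$ with $\alpha(s)=1$. A layer through $s$ is the component through $s$ of an intersection of kernels of such weights, so it has the form $sA_\ff$. A weight $\alpha$ is trivial on $sA_\ff$ if and only if $\alpha(s)=1$ and $d\alpha|_\ff=0$.
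\end{proof}

The layers $Z$ of $S_0$ give finitely many triples $D_Z$, and this list is stable under passing to $(D_Z)_\ff$. We take $p$ so large that the following hold for all of them.
\begin{itemize}
\item The layers and flats are the specializations of those over $\mathbb{C}$.
\item Centralizers of semisimple elements of the Lie algebras and their duals are connected.
\item The exponential is an equivariant bijection from nilpotent to unipotent elements, compatible with $\rho$ and with the action on $V$.
\item Propositions \ref{springer} and \ref{pure} below apply.
\end{itemize}
In Sections \ref{sec3}--\ref{sec5}, $D$ denotes any $\Fq$-form, split or not, of one of these triples.

\subsection{The index sets}
Let $T$ be a maximal torus of $G$, which need not contain $\rho(S)$. For a connected reductive subgroup $L$ of maximal rank in $G$, put
\[
\CN(L,T)=L\backslash\{g\in G:{}^gT\subset L\}.
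\]
This set is finite. If $L$ and $T$ are $F$-stable, Lang's theorem shows that every $F$-fixed coset has a representative in $G^F$, unique up to $L^F$. We always use such representatives. For $L'\subset L$, the fiber of the natural map
\begin{equation}\label{trans}
\CN(L',T)\to\CN(L,T)
\end{equation}
over $Lg$ is the set $\CN(L',{}^gT)$ formed inside $L$.

Let $I(T,S)$ be the set of pairs $(Z,g)$ with $Z$ a layer of $S$ and $g\in\CN(G_Z,T)$. Let $J(T,S)$ be the set of pairs $(\ff,g)$ with $\ff$ a flat and $g\in\CN(G_\ff,T)$. Since $\rho(Z)$ is central in $G_Z$, it lies in ${}^gT$. Hence a character $\theta$ of $T^F$ gives a function ${}^g\theta$ on $Z^F$ when $(Z,g)$ is $F$-fixed. Likewise $\lambda\in\ft^*$ gives a linear form $g\lambda$ on $\ff$.

\section{Deligne-Lusztig characters}\label{sec3}

Let $T$ be an $F$-stable maximal torus of $G$, and let $Q^G_T$ be its Green function, which takes integer values. For a Jordan decomposition $su\in G^F$, the character formula \cite[Theorem 4.2]{DL} reads
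\begin{equation}\label{dl}
R^G_{T,\theta}(su)=\sum_{g\in\CN(G_s,T)^F}{}^g\theta(s)\,Q^{G_s}_{{}^gT}(u).
\end{equation}
Let $\varepsilon_G$ be $-1$ to the power of the $\Fq$-rank of $G$. For any positive system of roots of $T$, we have $\varepsilon_G\varepsilon_T=(-1)^r$, where $r$ is the number of positive roots which $F$ makes negative (cf. \cite[Section 7.5]{C}).

Fix a nontrivial additive character $\psi$ of $\Fq$, and identify $\ft^*$ with the $T$-fixed part of $\fg^*$. The next result is due to T. A. Springer and D. Kazhdan \cite{Sp1, Kaz}; see also \cite[Chapter 7]{Le1}.

\begin{proposition}\label{springer}
Assume that $p$ is large. Let $\lambda\in(\ft^*)^F$ be regular, with coadjoint orbit $\CO_\lambda$. For a Jordan decomposition $x+N\in\fg^F$,
\[
\sum_{\xi\in\CO_\lambda^F}\psi(\xi(x+N))=\varepsilon_G\varepsilon_T\,q^{\dim\CB_G}\sum_{g\in\CN(G_x,T)^F}\psi((g\lambda)(x))\,Q^{G_x}_{{}^gT}(\exp N).
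\]
\end{proposition}

We also use the behavior of Green functions under powers of $F$ (see \cite[Section 5]{R}, and also \cite{Ge}).

\begin{proposition}\label{green}
There is an integer $m\geq1$ such that the following hold for all positive $\nu\equiv1\bmod m$. Representatives of the unipotent classes of $G^F$ also represent those of $G^{F^\nu}$. For a fixed unipotent $u\in G^F$, the order of its centralizer in $G^{F^\nu}$ and the value $Q^G_T(u)$ formed with $F^\nu$ are polynomials in $q^\nu$.
\end{proposition}

\section{Reeder's formula}\label{sec4}

In this section $T\subset G$ and $S\subset H$ are $F$-stable maximal tori.

\subsection{Primitive terms}
Put
\[
n(D,T,S)=\frac{1}{|H^F|}\sum_{u\in H^F\ \mathrm{unipotent}}Q^G_T(\rho(u))\,Q^H_S(u)\,\omega_V(u).
\]
Apply (\ref{dl}) to $R^H_{S,\eta}$, conjugate the semisimple part into $S$, and then apply (\ref{dl}) to $R^G_{T,\theta}$. Since $\omega_V(su)=\omega_{V_s}(u)$, we get the identity on which \cite{R} and \cite{LW} are based:
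\begin{equation}\label{reeder}
\langle R^G_{T,\theta}\cdot\omega_V,R^H_{S,\eta}\rangle_{H^F}=\sum_{s\in S^F}\ \sum_{g\in\CN(G_s,T)^F}{}^g\theta(s)\,\eta(s)^{-1}\,n(D_s,{}^gT,S).
\end{equation}

We define the {\sl primitive terms} $a(D,T,S)$ by the recursion
\begin{equation}\label{rec}
n(D,T,S)=\sum_{(\ff,g)\in J(T,S)^F}\frac{a(D_\ff,{}^gT,S)}{|A_\ff^F|}.
\end{equation}
There is one summand with $\ff=\fz$, namely $a(D,T,S)/|A^F|$. The others involve triples with fewer weights, so the recursion determines $a(D,T,S)$.

\begin{proposition}\label{layers}
Let $\langle{}^g\theta,\eta\rangle_{Z^F}$ denote the mean value of ${}^g\theta\cdot\eta^{-1}$ on $Z^F$. Then
\[
\langle R^G_{T,\theta}\cdot\omega_V,R^H_{S,\eta}\rangle_{H^F}=\sum_{(Z,g)\in I(T,S)^F}\langle{}^g\theta,\eta\rangle_{Z^F}\;a(D_Z,{}^gT,S).
\]
\end{proposition}

\begin{proof}
Substitute (\ref{rec}) for $D_s$ into (\ref{reeder}). By Lemma \ref{local} and (\ref{trans}), the resulting sum runs over $(Z,g)\in I(T,S)^F$ and $s\in Z^F$. If $Z=sA_\ff$, then $|Z^F|=|A_\ff^F|$. Summing over $s$ first gives the formula.
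\end{proof}

\begin{lemma}\label{rational}
Let $a_\nu$ be the primitive term formed with $F^\nu$. There are polynomials $P_1,P_2$ and an integer $m\geq1$ such that $P_2(q^\nu)\neq0$ and $a_\nu=P_1(q^\nu)/P_2(q^\nu)$ for all positive $\nu\equiv1\bmod m$.
\end{lemma}

\begin{proof}
The same statement for $n(D,T,S)$ follows from Proposition \ref{green}. For sufficiently divisible $m$, the maps $F$ and $F^\nu$ induce the same permutation of $J(T,S)$, and each $|A_\ff^{F^\nu}|$ is a polynomial in $q^\nu$. Now use (\ref{rec}) and induction.
\end{proof}

\subsection{Primitive terms as numbers of points}
Let
\[
\fa=\{(\lambda,\mu)\in\ft^*\times\fs^*:(\lambda+\mu)|_\fz=0\}.
\]
We call $(\lambda,\mu)\in\fa$ {\sl generic} if $\lambda$ and $\mu$ are regular and $(g\lambda+\mu)|_\ff\neq0$ for every $(\ff,g)\in J(T,S)$ with $\ff\neq\fz$. The generic elements form an open subset $\fa^\circ$, which is stable under both Weyl groups. It is nonempty, because for fixed regular $\lambda$ we exclude only finitely many proper affine subspaces of the possible $\mu$.

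Define the moment map $\Phi:\fg^*\times\fh^*\times V\times V^*\to\fh^*$ by
\[
\Phi(\xi,\zeta,v,v^*)(y)=\xi(d\rho(y))+\zeta(y)+v^*(yv).
\]
Let $X(\lambda,\mu)$ be its zero set in $\CO_\lambda\times\CO_\mu\times V\times V^*$. This is an affine variety on which $\bar H$ acts. Put $\varepsilon=\varepsilon_G\varepsilon_T\varepsilon_H\varepsilon_S$ and $d=d(D)$.

\begin{proposition}\label{count}
If $(\lambda,\mu)\in(\fa^\circ)^F$, then $|X(\lambda,\mu)^F|=\varepsilon\,q^{d}\,|\bar H^F|\,a(D,T,S)$.
\end{proposition}

\begin{proof}
We detect the equation $\Phi=0$ by averaging $\psi(\Phi(y))$ over $y\in\fh^F$. If $y=x+N$ is the Jordan decomposition, the sum over $(v,v^*)$ equals $q^{\dim V}\omega_{V_x}(\exp N)$. The sums over $\xi$ and $\zeta$ are given by Proposition \ref{springer}. Conjugating $x$ into $\fs$, as in (\ref{reeder}), we obtain
\[
|X(\lambda,\mu)^F|=\varepsilon\,q^{d-\dim\fz}\,|H^F|\sum_{x\in\fs^F}\ \sum_{g\in\CN(G_x,T)^F}\psi((g\lambda+\mu)(x))\,n(D_x,{}^gT,S).
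\]
The flats of $D_x$ are the flats of $D$ containing $x$. By (\ref{rec}) and (\ref{trans}), the double sum equals
\[
\sum_{(\ff,g)\in J(T,S)^F}\frac{a(D_\ff,{}^gT,S)}{|A_\ff^F|}\sum_{x\in\ff^F}\psi((g\lambda+\mu)(x)).
\]
By genericity the inner sum vanishes unless $\ff=\fz$, in which case it is $q^{\dim\fz}$. Finally $|H^F|/|A^F|=|\bar H^F|$.
\end{proof}

\section{Symplectic reductions}\label{sec5}

Let $\pi:\CM\to\fa^\circ$ be the family of affine quotients $\CM(\lambda,\mu)=X(\lambda,\mu)/\!/\bar H$. Fix an odd prime $\ell$ and invert it in $R$.

\begin{proposition}\label{pure}
Over $\mathbb{C}$, and over $k$ for large $p$, the following hold.

(i) For generic $(\lambda,\mu)$, all $\bar H$-orbits in $X(\lambda,\mu)$ are closed and have finite stabilizers. The variety $\CM(\lambda,\mu)$ is empty or rationally smooth of pure dimension $2d$.

(ii) The sheaves $R^i\pi_!\Ql$ are constant.

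(iii) Over $k$, the space $E^i(D,T,S)=H^0(\fa^\circ,R^i\pi_!\Ql)$ is pure of weight $i$.
\end{proposition}

\subsection{Extension of the family}
We work first over $\mathbb{C}$, and fix Borel subgroups $B_0\supset T$ and $B_0'\supset S$. Let $\tilde\fg$ be the variety of pairs $(B,\xi)\in\CB_G\times\fg^*$ such that $\xi$ vanishes on the Lie algebra of the unipotent radical of $B$. The natural map $\tilde\fg\to\ft^*$ is smooth. Its fibers are twisted cotangent bundles of $\CB_G$, with moment map $(B,\xi)\mapsto\xi$, and the fiber over a regular $\lambda$ is $\CO_\lambda$. Define $\tilde\fh\to\fs^*$ in the same way. Let
\[
\tilde X\subset\tilde\fg\times\tilde\fh\times V\times V^*
\]
be the closed subscheme where $(\lambda,\mu)\in\fa$ and $\Phi=0$. Its fiber over a generic $(\lambda,\mu)$ is $X(\lambda,\mu)$.

The set $\fa^\circ$ is defined by rational linear conditions and is stable under the Weyl groups. So it contains a strictly dominant integral pair $(\lambda_0,\mu_0)$. This pair defines an ample line bundle on $\CB_G\times\CB_H$, on which $A$ acts trivially. Let $\mathcal{L}$ be its pullback to $\tilde X$.

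\begin{lemma}\label{fixed}
Suppose that a point of $\tilde X$ is fixed by a torus $S'\subset H$ with $S'\supsetneq A$. Then it is not $\mathcal{L}$-semistable, and its parameter $(\lambda,\mu)$ is not generic.
\end{lemma}

\begin{proof}
Write the point as $(B,\xi,B',\zeta,v,v^*)$. After conjugating by $H$, we may assume that $B'=B_0'$ and $S'\subset S$. Let $\ff\neq\fz$ be the smallest flat containing the Lie algebra of $S'$. Then $D_{S'}=D_\ff$. Since $\rho(S')\subset B$, there is $g\in G$ with $B={}^gB_0$ and $\rho(S')\subset{}^gT$. Thus ${}^gT\subset G_\ff$, and $A_\ff$ fixes the point.

The restriction of $\Phi(\xi,\zeta,v,v^*)$ to $\ff$ is $g\lambda+\mu$. It vanishes, so $(\lambda,\mu)$ is not generic. The torus $A_\ff$ acts on the fiber of $\mathcal{L}$ with weight $\pm(g\lambda_0+\mu_0)|_\ff\neq0$, so the point is not semistable.
\end{proof}

A semistable point which is not stable degenerates to a semistable point whose stabilizer in $\bar H$ is reductive of positive dimension. By Lemma \ref{fixed}, every semistable point is therefore stable. If $(\lambda,\mu)$ is generic, the lemma also shows that no nontrivial one-parameter subgroup of $\bar H$ has a limit at a point of $X(\lambda,\mu)$. By the Hilbert-Mumford criterion, all these points are $\mathcal{L}$-stable, and their orbits in $X(\lambda,\mu)$ are closed.

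Over $\fa$, the map $\Phi$ takes values in $\mathrm{Lie}(\bar H)^*$. On each symplectic fiber it is the moment map for $\bar H$, so it is a submersion at points with finite stabilizer. Hence the stable locus $\tilde X^s$ is smooth over $\fa$, of relative dimension $2d+\dim\bar H$. Put
\[
\mathcal{Y}=\tilde X^s/\bar H .
\]
This is the coarse space of a Deligne-Mumford stack which is smooth over $\fa$ of relative dimension $2d$. Its restriction to $\fa^\circ$ is $\CM$. This proves (i) over $\mathbb{C}$. The stack and its coarse space have the same $\Ql$-cohomology, so Poincar\'e duality and Gysin sequences are available.

\subsection{Proof of Proposition \ref{pure}}
Let $\Gm$ act with weight $2$ on $\xi,\zeta$ and with weight $1$ on $v,v^*$. It acts on $\mathcal{Y}$, and with weight $2$ on $\fa$. The variety $\mathcal{Y}$ is projective over the affine variety $(\fa\times\fg^*\times\fh^*\times V\times V^*)/\!/H$, which $\Gm$ contracts to a point. Let $C$ be the fiber over that point. It is a projective variety.

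Fix $c\in\fa$, and let $f:Y\to\mathbb{A}^1$ be the pullback of $\mathcal{Y}$ along $t\mapsto t^2c$. Write $Y_t=f^{-1}(t)$. The map $f$ is equivariant for the action of weight $1$ on $\mathbb{A}^1$, so $Y\setminus Y_0\cong Y_1\times\Gm$. A variety which is proper and equivariant over a contracted affine cone has the cohomology of its fiber over the vertex \cite{Sp2}. Thus restriction gives isomorphisms
\begin{equation}\label{core}
H^*(\mathcal{Y})\cong H^*(Y)\cong H^*(Y_0)\cong H^*(C).
\end{equation}

Let $\kappa\in H^1(Y\setminus Y_0)$ be the pullback of the generator of $H^1(\Gm)$. For $b\in H^*(Y)$, the residue of $b\kappa$ along $Y_0$ is $\pm b|_{Y_0}$. By (\ref{core}) and the Gysin sequence,
\[
H^*(Y\setminus Y_0)=H^*(Y)\oplus H^*(Y)\kappa .
\]
By the K\"unneth formula, the quotient of the left side by the ideal generated by $\kappa$ is $H^*(Y_1)$. So restriction from $H^*(\mathcal{Y})$ to the cohomology of the fiber over $c$ is an isomorphism, for every $c$. By Poincar\'e duality, the pairing
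\[
R^i\pi_!\Ql\otimes H^{4d-i}(\mathcal{Y})\to\Ql(-2d)
\]
is then perfect on every stalk. This proves (ii) over $\mathbb{C}$.

Only finitely many triples occur. After enlarging $R$, all the varieties and morphisms above have models over $R$ with the same geometric properties on every geometric fiber. By generic base change \cite{D1}, we may assume that the cohomology groups and direct images above commute with specialization, and that the spaces $E^i$ form lisse sheaves on $\operatorname{Spec}R$. This gives (i), (ii) and the isomorphism $H^*(\mathcal{Y})\cong H^*(C)$ over $k$ for large $p$.

By \cite{D2}, the weights of $H^i(\mathcal{Y})$ are at least $i$ because $\mathcal{Y}$ is rationally smooth. They are at most $i$ because $C$ is projective. The pairing now gives (iii) for the split form. Any other form becomes split over a finite extension, so (iii) holds in general. \qed

\subsection{Calculation of $a(D,T,S)$}

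\begin{proposition}\label{tate}
The space $E^i=E^i(D,T,S)$ is zero unless $i=2(d+j)$ with $0\leq j\leq d$. The eigenvalues of $F$ on $E^{2(d+j)}$ are $q^{d+j}$ times roots of unity, and
\[
a(D,T,S)=\varepsilon\,q^{-d}\sum_{j=0}^{d}\Tr(F,E^{2(d+j)}).
\]
\end{proposition}

\begin{proof}
Put $e(\nu)=\sum_i(-1)^i\Tr(F^\nu,E^i)$. Take $m,P_1,P_2$ as in Lemma \ref{rational}, with $m$ so divisible that $\varepsilon$ is the same for all $\nu\equiv1\bmod m$. For large $\nu$ there is a generic $(\lambda,\mu)$ fixed by $F^\nu$. By Lang's theorem, an $F^\nu$-stable $\bar H$-orbit with finite stabilizer has $|\bar H^{F^\nu}|$ rational points. Propositions \ref{count} and \ref{pure} and the Lefschetz trace formula give
\[
e(\nu)=|\CM(\lambda,\mu)^{F^\nu}|=\varepsilon\,q^{d\nu}a_\nu .
\]
Hence, for large $\nu\equiv1\bmod m$,
\begin{equation}\label{exp}
P_2(q^\nu)\,e(\nu)=\varepsilon\,q^{d\nu}P_1(q^\nu).
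\end{equation}
Both sides are finite linear combinations of functions $\nu\mapsto\alpha^\nu$ with $\alpha\neq0$. By Vandermonde's determinant, (\ref{exp}) also holds for $\nu=1$. So $a(D,T,S)=\varepsilon q^{-d}e(1)$, even if $\fa^\circ$ has no $\Fq$-point.

To study the eigenvalues we may replace $F$ by a power. So assume that they generate, together with $q$, a torsion-free group $\Lambda$. The functions $\alpha^\nu$, for $\alpha\in\Lambda$, are linearly independent on every arithmetic progression. Thus (\ref{exp}) is an identity in the group algebra of $\Lambda$. This algebra is free over the group algebra of $q^{\mathbb{Z}}$, with a basis indexed by cosets. It follows that the alternating formal sum of the eigenvalues is supported on $q^{\mathbb{Z}}$. By purity, eigenvalues from different degrees cannot cancel. So every eigenvalue is an integral power of $q$, and $E^i=0$ for odd $i$.

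Finally, $\CM(\lambda,\mu)$ is affine and rationally smooth of dimension $2d$, so $E^i=0$ unless $2d\leq i\leq4d$.
\end{proof}

\section{Branching laws}\label{sec6}

\subsection{Deligne-Lusztig characters}
For $\iota=(Z,g)\in I(T,S)$, write $d_\iota=d(D_Z)$ and $E^i_\iota=E^i(D_Z,{}^gT,S)$. If $\iota$ is $F$-fixed, put $\varepsilon_\iota=\varepsilon_{G_Z}\varepsilon_T\varepsilon_{H_Z}\varepsilon_S$. Propositions \ref{layers} and \ref{tate} give all the coefficients of Reeder's polynomial.

\begin{theorem}\label{all}
Let $p$ be large, and let $(G,H,V)$ be any $\Fq$-form of the given triple. Then
\[
\langle R^G_{T,\theta}\cdot\omega_V,R^H_{S,\eta}\rangle_{H^F}=\sum_{\iota=(Z,g)\in I(T,S)^F}\varepsilon_\iota\,\langle{}^g\theta,\eta\rangle_{Z^F}\,q^{-d_\iota}\sum_{j=0}^{d_\iota}\Tr(F,E_\iota^{2(d_\iota+j)}).
\]
\end{theorem}

For $V=0$ we have $d_\iota=\dim Z+\dim\CB_{G_Z}-\dim\CB_{H_Z}-\dim S$, which is the integer $\delta_\iota$ of \cite{LW}. In the case treated there $\delta_\iota\leq0$, so all the reductions are finite sets.

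\subsection{Proof of Theorem \ref{main}}
We return to the split triple. For $\iota=(Z,g)$, we parametrize the family $\CM_\iota$ of $(D_Z,{}^gT,S)$ by pairs $(\lambda,\mu)\in\ft^*\times\fs^*$, using the orbits $G_Zg\lambda$ and $H_Z\mu$. This family depends only on the coset $G_Zg$. An element $(x,y)\in G\times H$ defines a bijection
\[
I(T,S)\to I({}^xT,{}^yS),\qquad (Z,g)\mapsto({}^yZ,\rho(y)gx^{-1}).
\]
It also defines isomorphisms of the corresponding families, by $(\lambda,\mu)\mapsto(x\lambda,y\mu)$ on the base and by the action of $y$ on $(\xi,\zeta,v,v^*)$. The subgroup $T\times S$ acts trivially, since we have divided by $H_Z\supset S$.

Let $o_\iota$ be the line spanned by the positive systems of roots of $T\times S$ in $g^{-1}G_Zg\times H_Z$, subject to the relation $[\Pi]=(-1)^{|\Pi\setminus\Pi'|}[\Pi']$. If $\iota$ is $F$-fixed, then $F$ acts on $o_\iota$ by $\varepsilon_\iota$. Define
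\[
\CH^j(T,S)=\bigoplus_{\iota\in I(T,S)}E_\iota^{2(d_\iota+j)}(d_\iota+j)\otimes o_\iota,\qquad \CH^j=\CH^j(T_0,S_0),
\]
where $(d_\iota+j)$ is a Tate twist. By the previous paragraph, $W_G\times W_H$ acts on $\CH^j$, and this action commutes with $F$. By Proposition \ref{tate}, applied to a power of $F$, the eigenvalues of $F$ on $\CH^j$ are roots of unity.

Let $(w,w')\in W_G\times W_H$. Conjugating $(T_0,S_0)$ to $(T_w,S_{w'})$ identifies the operator $(w,w')F$ on $\CH^j$ with the operator $F$ on $\CH^j(T_w,S_{w'})$. A convention which inverts $(w,w')$ gives the same trace, since elements of Weyl groups are conjugate to their inverses. Only the $F$-fixed summands of $\CH^j(T_w,S_{w'})$ contribute to the trace. So Theorem \ref{all}, with $\theta=1$ and $\eta=1$, becomes
\[
\langle R^G_{T_w,1}\cdot\omega_V,R^H_{S_{w'},1}\rangle_{H^F}=\sum_{j\geq0}q^j\,\Tr((w,w')F,\CH^j).
\]
Averaging against $\chi(w)\chi'(w')$, we obtain, whenever $p$ is large,
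\begin{equation}\label{trace}
\langle R^G_\chi\cdot\omega_V,R^H_{\chi'}\rangle_{H^F}=\sum_{j\geq0}q^j\,\Tr\bigl(F,\operatorname{Hom}_{W_G\times W_H}(\chi\boxtimes\chi',\CH^j)\bigr).
\end{equation}

Enlarge $R$ so that all layers of $S_0$ are defined over it. As in the proof of Proposition \ref{pure}, we may assume that the spaces $\CH^j$ are the stalks of lisse sheaves on $\operatorname{Spec}R$ with an action of $W_G\times W_H$. In particular, the representation $\CH^j$ does not depend on the finite field. Choose lattices in these sheaves, and pass to a finite \'etale cover on which they are constant modulo $\ell$. Every eigenvalue of $F$ is then a root of unity congruent to $1$ modulo $\ell$. Since $\ell$ is odd, it equals $1$. So each trace in (\ref{trace}) is a dimension, which proves the theorem. \qed

\subsection{Proof of Corollary \ref{cor}}
(i) Take $V=0$ and the diagonal map $H\to G=H^{n-1}$. The $R^H_\chi$ are rational-valued, so Theorem \ref{main} applies. For the layer $Z=S_0$, the groups $G_Z$ and $H_Z$ are tori and every reduction is a point. This layer contributes to $\CH^0$ the permutation representation of $W_H^n$ on the cosets of the diagonal subgroup. The bound follows by Frobenius reciprocity.

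(ii) The permutation character of $G^F$ on $(G/P)^F$ is $\sum_\chi\langle\chi,1\rangle_{W_P}R^G_\chi$, where $W_P$ is the Weyl group of a Levi subgroup of $P$. The trivial character of $H^F$ is $R^H_1$. So the number of orbits is a sum of multiplicities as in Theorem \ref{main}.

(iii) Identify $\fh$ with $\fh^*$. The variety in question is
\[
\Bigl\{(x_i,y_i,\zeta_j)\in\fh^{2r}\times\CO_{\lambda_1}\times\cdots\times\CO_{\lambda_n}:\ \sum_i[x_i,y_i]+\sum_j\zeta_j=0\Bigr\}\Big/\!\!\Big/H,
\]
where $r\geq0$, $n\geq1$, and the $\lambda_j\in\fs_0^*$ are regular. Genericity means that $\sum_j\lambda_j$ vanishes on the center of $\fh$, and that no sum $\sum_jw_j\lambda_j$ with $w_j\in W_H$ vanishes on the center of a proper Levi subalgebra containing $\fs_0$. For $G=H^{n-1}$ and $V=\fh^r$, the flats are the centers of the Levi subalgebras containing $\fs_0$. So the variety is a generic fiber $\CM(\lambda,\mu)$. For $R$ as in the last subsection, it has $\sum_i\dim E^{2i}\,q^i$ points. \qed

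\medskip

As an illustration, let $H=\mathrm{PGL}_2$, $G=H^3$ and $V=0$. There are two layers, $S_0$ and $\{1\}$. The first gives eight points. The second gives the deformed Kleinian surface of type $D_4$, which has $q^2+4q$ points. So $H^F$ has $8+(q+4)$ orbits on $\mathbb{P}^1(\Fq)^4$. This agrees with the direct count $(q-2)+6+7+1$ by the number of distinct points.

\section{Indecomposable orbits}\label{sec7}

We prove Theorem \ref{kac}. Take $G=1$ and omit $T$ from the notation. A point of $V$ is indecomposable exactly when $A$ is a maximal torus of its stabilizer. For any $\Fq$-form $D$, let $K(D)$ be the number of $F$-stable orbits of such points. Put
\[
\bar a(D)=\frac{1}{|H^F|}\sum_S|S^F|\,a(D,S),
\]
where $S$ runs over all $F$-stable maximal tori of $H$.

\begin{proposition}\label{indec}
We have $K(D)=\bar a(D)$.
\end{proposition}

\begin{proof}
Call a torus $A'\subset H$ {\sl special} if it is the largest central torus of $H_{A'}$ which acts trivially on $V_{A'}$. The special tori inside a maximal torus $S$ are the tori $A_\ff$. Let $U$ be the number of pairs $(u,v)\in H^F\times V^F$ with $u$ unipotent and $uv=v$. We compute $U$ in two ways.

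The trivial character of $H^F$ is $|H^F|^{-1}\sum_S|S^F|R^H_{S,1}$. Hence $U=\sum_S|S^F|\,n(D,S)$. Inserting (\ref{rec}) and exchanging the sums gives
\begin{equation}\label{u1}
U=\sum_{A'}\frac{|H_{A'}^F|}{|A'^F|}\,\bar a(D_{A'}),
\end{equation}
where $A'$ runs over the $F$-stable special tori.

On the other hand, fix $v\in V^F$ and let $L$ be the identity component of its stabilizer. If $\exp N$ fixes $v$, then so does every $\exp(tN)$. So all unipotent elements of the stabilizer lie in $L$. Apply Steinberg's counts of unipotent elements and of $F$-stable maximal tori (see \cite{C}) to the reductive quotient of $L$. They show that $L^F$ has $q^{\dim L-\dim A'}$ unipotent elements, and that $L$ has $q^{\dim L-\dim C_L(A')}$ maximal tori stable under $F$, where $A'$ is any maximal torus of $L$. The group $C_L(A')/A'$ is connected and unipotent. Therefore the number of unipotent elements of $L^F$ is
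\[
\sum_{A'}\frac{|C_L(A')^F|}{|A'^F|},
\]
summed over the $F$-stable maximal tori of $L$.

A torus $A'$ is maximal in $L$ if and only if it is special and $v$ is an indecomposable point of $V_{A'}$ for $H_{A'}$. In that case $C_L(A')$ is the connected stabilizer of $v$ in $H_{A'}$. By Lang's theorem, the sum of $|C_L(A')^F|$ over the rational points $v$ of an $F$-stable $H_{A'}$-orbit is $|H_{A'}^F|$. Summing over $v$, we obtain
\begin{equation}\label{u2}
U=\sum_{A'}\frac{|H_{A'}^F|}{|A'^F|}\,K(D_{A'}).
\end{equation}
By induction on the number of weights, the terms with $A'\neq A$ in (\ref{u1}) and (\ref{u2}) agree. So the terms with $A'=A$ agree as well.
\end{proof}

For the split triple, $\bar a(D)$ is the average of $a(D,S_w)$ over $w\in W_H$. Let $\CH^j_A$ be the summand of $\CH^j$ attached to the layer $A$. It is stable under $W_H$. For $R$ as in the proof of Theorem \ref{main}, Propositions \ref{tate} and \ref{indec} give
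\[
K_{H,V}(q)=\sum_{j\geq0}\dim(\CH^j_A)^{W_H}\,q^j .
\]
This proves Theorem \ref{kac}.

\end{document}
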